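\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{emp}[thm]{Example}

\newcommand{\e}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title{Explicit quasi-triviality and classification\\ of integrable scalar evolutionary PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}
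\maketitle

\begin{abstract}
We give explicit quasi-triviality, up to a Miura transformation, for all integrable viscous or dispersive perturbations of the Riemann--Hopf equation. This proves the conjectures of Arsie, Lorenzoni and Moro for these equations. At zero dispersion we construct further integrable hierarchies, which disprove the Hodge universality conjecture.
\end{abstract}

\section{Introduction}
The Korteweg--de Vries (KdV) equation
\begin{equation}\label{kdv}
u_t=uu_x+\frac{\e^2}{12}u_{xxx}
\end{equation}
is obtained from the Riemann--Hopf equation $v_t=vv_x$ by a substitution \cite{BGI,DZ}
\begin{equation}\label{qkdv}
u=v+\p_x^2\Bigl(\frac{\e^2}{24}\log v_x+\sum_{g\ge2}\e^{2g}M_g(v_x,v_{xx},\dots)\Bigr).
\end{equation}
Although this substitution is singular at $v_x=0$, it turns every flow $v_s=h(v)v_x$ into a flow that is polynomial in the derivatives at each order in~$\e$. This paper is about the substitutions with this property.

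Let $\OO$ be the ring of smooth complex-valued functions on an open interval~$J$. (All proofs also apply to holomorphic functions on a disc.) Put $u_j=\p_x^ju$ and $\deg u_j=j$. We consider equations
\begin{equation}\label{pde}
u_t=P=uu_1+\sum_{m\ge1}\e^mP^{[m]},\qquad P^{[m]}\in\OO[u_1,u_2,\dots],\quad \deg P^{[m]}=m+1 .
\end{equation}
A leading term $f(u)u_1$ with $f'\neq0$ is brought to this form by taking $f(u)$ as the unknown. A \emph{Miura transformation} is a substitution $u\mapsto u+\sum_{m\ge1}\e^mW^{[m]}$ with $W^{[m]}\in\OO[u_1,u_2,\dots]$ of degree~$m$. In a \emph{quasi-Miura transformation}, $u_1^{-1}$ and $\log u_1$ are also allowed. A \emph{symmetry} of~\eqref{pde} is a commuting flow $u_s=h(u)u_1+O(\e)$ with corrections of the same form as in~\eqref{pde}. We call it \emph{nontrivial} if $h''$ has no zeros. The equation is \emph{integrable} if it has a symmetry for every $h\in\OO$.

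Let $b_m(u)$ be the coefficient of $u_{m+1}$ in $P^{[m]}$, and $a(u)$ the coefficient of $u_1^2$ in $P^{[1]}$. These functions are Miura invariants, and the $b_m$ form the \emph{quasilinear part} of the equation~\cite{ALM2}. We call \eqref{pde} \emph{viscous} if $b_1$ has no zeros, and \emph{dispersive} if $b_1\equiv0$ and $b_2$ has no zeros.

Liu and Zhang~\cite{LZ} showed by a recursion that every equation~\eqref{pde} is \emph{quasi-trivial}: it comes from $v_t=vv_x$ by a quasi-Miura transformation. For KdV the transformation is known explicitly.

\smallskip
\noindent\textbf{Dubrovin--Yang's Theorem (\cite[Theorem 1.1]{DY}).}
\emph{The coefficients of the functions $M_g$ in~\eqref{qkdv} are explicit linear combinations of the intersection numbers
$\langle\tau_{i_1}\cdots\tau_{i_n}\rangle_g=\int_{\overline{\mathcal M}_{g,n}}\psi_1^{i_1}\cdots\psi_n^{i_n}$.}
\smallskip

The same paper treats the Hodge hierarchy, which depends on a sequence of constants, and the Burgers hierarchy. We ask for a formula that covers the whole class.

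\smallskip
\noindent\textbf{Problem A.} \emph{Find all integrable dispersive equations, together with their quasi-triviality.}
\smallskip

Arsie, Lorenzoni and Moro~\cite{ALM2} conjectured that an integrable equation is determined up to Miura equivalence by its quasilinear part. For dispersive conservation laws they also conjectured that the odd $b_m$ vanish and that the even ones are arbitrary functions. Buryak and Rossi~\cite{BR} realized arbitrary constant~$b_{2g}$, and Buryak, Xu and Yang~\cite{BXY} realized linear ones. A family with one functional parameter was constructed by Yang and Zagier~\cite{YZ}. For tau-symmetric Hamiltonian hierarchies with $b_2\ne0$, the classification was recently completed by Hern\'andez Iglesias~\cite{HI}.

We need some notation. As in~\cite{DY}, $\mathbb Y_n$ is the set of partitions of~$n$, $\ell(\lambda)$ is the length of~$\lambda$, and $m(\lambda)!$ is the product of the factorials of the multiplicities of its parts. We write $v_{\lambda+1}=\prod_iv_{\lambda_i+1}$, and similarly for other letters. Put $\phi_0=0$ and
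\begin{equation}\label{phi}
\phi_n=-\sum_{\mu\in\mathbb Y_{n-1}}\frac{(-1)^{\ell(\mu)}\,(n-1+\ell(\mu))!}{m(\mu)!\,\prod_i(\mu_i+1)!}\;\frac{v_{\mu+1}}{v_1^{\,n+\ell(\mu)}},\qquad n\ge1 .
\end{equation}
The parameter of our formula is a formal pseudo-differential operator \emph{in the dependent variable},
\[
R=r_0(v)+r_1(v)\p_v^{-1}+r_2(v)\p_v^{-2}+\cdots,\qquad r_j\in\OO,\quad r_0\text{ without zeros}.
\]
Write $\p_v^n\circ R=\sum_{m\le n}R_{nm}\p_v^m$ and $\p_v^n\circ R^{-1}=\sum_{m\le n}S_{nm}\p_v^m$. For $i,j,n\ge0$ define
\begin{equation}\label{TE}
T_i=\sum_{m=0}^iS_{im}\phi_m,\qquad E_{ij}=(-1)^j\sum_{m=0}^iS_{im}R_{m,-1-j},\qquad
\Lambda_n(z)=\sum_{m\ge n}\frac{S_{mn}\,z^{2m+1}}{4^m(2m+1)!!}.
\end{equation}
For $2g-2+n>0$ define
\begin{equation}\label{V}
V_g(i_1,\dots,i_n)=\sum_{\lambda\in\mathbb Y_{3g-3+n-i_1-\dots-i_n}}
\frac{\langle\tau_{i_1}\cdots\tau_{i_n}\tau_{\lambda+1}\rangle_g}{m(\lambda)!}\;T_{\lambda+1}\,(r_0v_1)^{2g-2+n+\ell(\lambda)} .
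\end{equation}
A \emph{stable tree} is a finite rooted tree with the following data. Each vertex $\nu$ has a genus $g_\nu\ge0$. Each edge $e$ has a label $i_e\ge0$ at its end nearer to the root and a label $j_e\ge0$ at its other end. The root has two additional labels~$0$. The list $I_\nu$ of labels at $\nu$ must satisfy $2g_\nu-2+|I_\nu|>0$. For a given total genus, only finitely many stable trees have $\prod_\nu V_{g_\nu}(I_\nu)\ne0$.

\begin{thm}\label{thmA}
\emph{(a)} For every $R$, the sum over stable trees
\begin{equation}\label{main}
u=v+\sum_\Gamma\frac1{|\mathrm{Aut}\,\Gamma|}\prod_{e}E_{i_ej_e}(v)\prod_{\nu}\e^{2g_\nu}V_{g_\nu}(I_\nu)
\end{equation}
is a quasi-Miura transformation that takes $v_t=vv_x$ to an integrable dispersive equation $\mathrm{KdV}_R$ of the form~\eqref{pde}. Its hierarchy is Miura equivalent to a hierarchy of conservation laws, even in~$\e$.

\emph{(b)} The quasilinear part of $\mathrm{KdV}_R$ is given by $b_{2g-1}=0$ and
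\begin{equation}\label{disp}
\Lambda_1(z)=\sum_{g\ge1}b_{2g}\,\Lambda_0(z)^{2g+1}.
\end{equation}
Every sequence $b_2,b_4,\ldots\in\OO$ with $b_2$ without zeros occurs, for exactly one $R$ up to sign.

\emph{(c)} Every dispersive equation with one nontrivial symmetry is Miura equivalent to $\mathrm{KdV}_R$, with $R$ determined by~\eqref{disp}. So it is integrable, and its quasi-triviality is \eqref{main} followed by a Miura transformation.
\end{thm}

The proof is completed in Section~\ref{secA}. No Hamiltonian structure or tau-structure is assumed. For $R=1$ all $E_{ij}$ vanish, only one-vertex trees remain, and \eqref{main} is the formula of~\cite{DY}.

\smallskip
\noindent\textbf{Problem B.} \emph{Do the same for viscous equations.}
\smallskip

Let $\alpha,\beta\in\OO$ have no zeros. Put $\phi(s)=\sum_n\phi_n(s-v)^n/n!$ and
\begin{equation}\label{gauss}
\langle f\rangle=\frac1{\sqrt{2\pi\e}}\int f(s)\exp\Bigl(\alpha(s)\Bigl(\frac1\e\int_v^s\beta(s')\phi(s')\,ds'-\theta\Bigr)\Bigr)ds .
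\end{equation}
This is a formal Gaussian integral at $s=v$, and $\theta=\frac1{2\alpha(v)}\log\frac{v_1}{\alpha(v)\beta(v)}+O(\e)$ is fixed by $\langle1\rangle=1$.

\begin{thm}\label{thmB}
The substitution $u=\langle s\rangle$ is a quasi-Miura transformation that takes $v_t=vv_x$ to an integrable equation~\eqref{pde} with
\begin{equation}\label{ab}
b_1=\frac1{2\alpha\beta},\qquad a=-\frac{\alpha'}{\alpha}\,b_1 .
\end{equation}
Every viscous equation with one nontrivial symmetry is Miura equivalent to the equation of this family with the same $b_1$ and~$a$.
\end{thm}

Thus integrable viscous equations depend on two arbitrary functions, and viscous conservation laws on one. This was conjectured in \cite{LZ} and \cite{ALM1}, respectively (see \cite[Table~1]{ALM2}).

\smallskip
\noindent\textbf{Problem C.} \emph{Do these statements extend to the case $b_1\equiv b_2\equiv0$?}
\smallskip

The Hodge universality conjecture of Dubrovin, Liu, Yang and Zhang \cite[Conjecture~1.7]{DLYZ} says that every nontrivial tau-symmetric Hamiltonian deformation of the Riemann hierarchy is equivalent to a Hodge hierarchy. Hodge hierarchies have $b_2\ne0$, so the conjecture predicts that a deformation with $b_2=0$ is trivial \cite[Conjecture~6.1]{DLYZ}. This is the part not treated in~\cite{HI}. It turns out to be false.

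\begin{thm}\label{thmC}
\emph{(a)} If $b_1\equiv b_2\equiv0$ and \eqref{pde} has a nontrivial symmetry, then all $b_m$ vanish.

\emph{(b)} For every $g\ge9$ there is an integrable equation
\begin{equation}\label{exotic}
u_t=\p_x\frac{\delta}{\delta u}\int\Bigl(\frac{u^3}6+\e^{2g}u_{xx}^{\,g}+O(\e^{4g})\Bigr)dx
\end{equation}
whose hierarchy is Hamiltonian and tau-symmetric. It is Miura equivalent neither to the Riemann--Hopf equation nor to the first equation of a Hodge hierarchy.

\emph{(c)} For every $r\ge2$ there is an equation~\eqref{pde}, with all $b_m\equiv0$, that has a symmetry with leading term $h(u)u_1$ if and only if $h$ is a polynomial of degree at most~$r$.
\end{thm}

By (a), Theorems \ref{thmA} and~\ref{thmB} describe every integrable equation with nonzero quasilinear part, near a generic point where that part is nonzero. By (b), a vanishing quasilinear part does not determine an integrable conservation law. By (c), one symmetry does not then imply integrability, so Fokas's conjecture (cf.~\cite{LZ}) fails in the class~\eqref{pde}.

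\paragraph{Organization of the paper.}
Section~\ref{secR} contains two lemmas on the Riemann hierarchy. In Section~\ref{secS} we find the restrictions imposed by one symmetry and prove uniqueness. Problems A, B and C are solved in Sections \ref{secA}, \ref{secB} and~\ref{secC}. Section~\ref{secEnd} lists what remains open. One computation is deferred to Appendix~\ref{app}.

\section{Riemann hierarchy and Itzykson--Zuber variables}\label{secR}
Let $\B=\OO[v_1^{\pm1},\log v_1,v_2,\dots][[\e]]$, with $\deg\e=-1$ and $\deg\log v_1=0$. Let $D_h$ be the derivation along $v_s=h(v)v_1$, so that $D_1=\p_x$. The commutator of two flows is
\[
[F,G]=\sum_{j\ge0}\Bigl(\frac{\p F}{\p v_j}\,\p_x^jG-\frac{\p G}{\p v_j}\,\p_x^jF\Bigr).
\]
By Lagrange inversion, \eqref{phi} says that $-\sum\phi_nz^n/n!$ is the compositional inverse of $\sum_{n\ge1}v_nx^n/n!$. Thus $-\phi_n$ is the $n$th derivative of the inverse function $x(v)$, and $\phi_n+\delta_{n,1}$, $n\ge1$, are the Itzykson--Zuber variables \cite{IZ,Zhou,DY}. We have $\phi_1=-1/v_1$ and $\deg\phi_n=-1$. Along $D_h$ the inverse function moves with velocity $-h$, so
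\begin{equation}\label{Dphi}
D_h\phi_n=h^{(n)}(v)+\phi_{n+1}D_hv,\qquad n\ge0 .
\end{equation}

\begin{lem}[cf.\ {\cite[Lemma 4.1]{LZ}}]\label{kernel}
If $X\in\OO[v_1^{\pm1},v_2,\dots]$ is homogeneous of degree greater than~$1$ and $[vv_1,X]=0$, then $X=0$.
\end{lem}
\begin{proof}
Write $X=v_1\xi$ with $\xi\in\OO[\phi_1^{\pm1},\phi_2,\dots]$. By \eqref{Dphi}, $[vv_1,X]=-v_1(D_v-v\p_x)\xi=-v_1\,\p\xi/\p\phi_1$. So $\xi$ is a polynomial in $\phi_2,\phi_3,\dots$, and such a polynomial has no part of positive degree.
\end{proof}

The next lemma is our criterion of integrability.

\begin{lem}\label{crit}
Let $y_0=u,y_1,y_2,\ldots\in\B$ satisfy $\deg y_n=n$ and $u=v+O(\e)$. Suppose that, modulo~$\e$, the series $\sum_{n\ge1}y_nx^n/n!$ is inverse to $-\sum_{n\ge1}T_nz^n/n!$, where $T_n=\sum_{m\le n}\sigma_{nm}(v)\phi_m$ and the $\sigma_{nn}$ have no zeros. Let $\Y=\OO[y_1,y_2,\dots][[\e]]\subset\B$, the coefficients being functions of~$u$. Then the $y_n$, $n\ge1$, are free generators, and $\Y\cap\e\B=\e\Y$.

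If moreover $D_hy_n\in\Y$ for all $h$ and $n\ge0$, then $\Y=\OO[u_1,u_2,\dots][[\e]]$, and $u_t=D_vu$ is an integrable equation~\eqref{pde}.
\end{lem}
\begin{proof}
A bar denotes reduction modulo~$\e$. The passages from $(v_n)$ to $(\phi_n)$, to $(T_n)$ and to $(\bar y_n)$ are triangular and invertible. Hence $\bar y_1^{\pm1},\bar y_2,\dots$ freely generate $\OO[v_1^{\pm1},v_2,\dots]$, which gives the first assertion. Also $v_n=\sigma_n\bar y_n+L_n$, where $\sigma_n\in\OO$ is invertible, $L_1=0$ and $L_n\in\OO[\bar y_1^{\pm1},\dots,\bar y_{n-1}]$.

If the $D_h$ preserve~$\Y$, then $u_n=D_1^nu\in\Y$. Since $\bar u_n=v_n$, each $L_n$ is a polynomial. So the $\bar y_n$ are polynomials in the~$v_j$, and by successive approximation the $u_n$ generate~$\Y$. The commuting flows $u_s=D_hu$ are therefore polynomial in the $u_j$. They have degree~$1$ and leading terms $h(u)u_1$.
\end{proof}

\section{Symbols and symmetries}\label{secS}
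We use the symbolic method of Gel'fand and Dikii, as applied to symmetries by Sanders and Wang~\cite{SW}. The elimination in Theorem~\ref{unique} has a Hamiltonian, constant-coefficient counterpart in~\cite{HI}.

In this section we put $\e=1$, since its powers can be recovered from degrees. Let $\mm^n$ be the set of series whose monomials have at least $n$ factors $u_j$, $j\ge1$. The \emph{symbols} of $F\in\mm$ are the symmetric series
\[
F_n(k_1,\dots,k_n)=\sum_{j_1,\dots,j_n\ge0}\frac{\p^nF}{\p u_{j_1}\cdots\p u_{j_n}}(u,0,0,\dots)\,k_1^{j_1}\cdots k_n^{j_n}\in\OO[[k_1,\dots,k_n]].
\]
They satisfy $F_{n+1}(k_1,\dots,k_n,0)=\p_uF_n$. The map $F\mapsto F_n$ identifies $\mm^n/\mm^{n+1}$ with the symmetric series divisible by $k_1\cdots k_n$. Write $k_I=\sum_{i\in I}k_i$; for instance $k_{12}=k_1+k_2$. The Leibniz rule gives
\begin{equation}\label{br}
[F,G]_n=\sum_{\emptyset\ne I\subset\{1,\dots,n\}}F_{n-|I|+1}\bigl(k_I,(k_j)_{j\notin I}\bigr)\,G_{|I|}\bigl((k_i)_{i\in I}\bigr)-(F\leftrightarrow G).
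\end{equation}
In any number of variables put $\Delta_F=F_1(\sum k_i)-\sum F_1(k_i)$ and $\Pi_m=(\sum k_i)^m-\sum k_i^m$. If $G\in\mm^n$, then $[F,G]\in\mm^n$ and $[F,G]_n=\Delta_FG_n$.

Say that $P$ is \emph{of type $m$} if $b_1\equiv\dots\equiv b_{m-1}\equiv0$ and $b:=b_m$ has no zeros. Throughout this section $P$ is of type~$m$, and $Q=h(u)u_1+\cdots$ is a nontrivial symmetry. We have $P_1=uk+\sum_j b_jk^{j+1}$ and $P_2=k_{12}+\cdots$. By~\eqref{br},
\begin{gather}
\Delta_PQ_2=\Delta_QP_2,\label{R2}\\
\Delta_PQ_3-\Delta_QP_3+\sum_{\rm cyc}\bigl(P_2(k_{12},k_3)Q_2(k_1,k_2)-Q_2(k_{12},k_3)P_2(k_1,k_2)\bigr)=0 .\label{R3}
\end{gather}
Put $B=P_2/\Delta_P$. Using \eqref{R2} and $\Delta_F(k_1,k_2,k_3)=\Delta_F(k_{12},k_3)+\Delta_F(k_1,k_2)$, we rewrite \eqref{R3} as
\begin{equation}\label{R3b}
\Delta_PN_Q=\Delta_QN_P,\qquad N_F:=F_3-\sum_{\rm cyc}B(k_1,k_2)F_2(k_{12},k_3).
\end{equation}
The coefficient of $k_2$ in \eqref{R2} is
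\[
\p_kQ_1=h+\kappa\,\p_uQ_1,\qquad \kappa:=\frac{\p_kP_1-u}{\p_uP_1}=(m+1)bk^{m-1}+\cdots.
\]
This determines $Q_1$ recursively, and the solution is
\begin{equation}\label{omega}
Q_1=\sum_{j\ge0}h^{(j)}\omega_j,\qquad \omega_0=k,\qquad \p_k\omega_j=\kappa\,(\omega_{j-1}+\p_u\omega_j),\quad \omega_j=O(k^{jm+1}).
\end{equation}
Here $\omega_1=P_1-uk$ and $\omega_2=\frac{m+1}{2m+1}b^2k^{2m+1}+\cdots$.

Given $c\in J$, we \emph{normalize $Q$ at $c$} by replacing it with the linear combination of $Q,P,u_1$ for which $h(c)=h'(c)=0$ and $h''(c)=1$. Then at $u=c$
\begin{equation}\label{lead}
\Delta_P=b\,\Pi_{m+1}+\cdots,\qquad \Delta_Q=\frac{m+1}{2m+1}\,b^2\,\Pi_{2m+1}+\cdots,\qquad Q_3=k_{123}+\cdots,
\end{equation}
where dots denote terms of higher degree. Divisibility at $u=c$ refers to the factorial ring $\CC[[k_1,\dots,k_n]]$. Two series with coprime lowest forms are coprime. We shall use that
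\begin{equation}\label{coprime}
\Pi_2,\Pi_3\text{ are coprime for }n\ge3,\qquad \Pi_3,\Pi_5\text{ are coprime for }n\ge4 .
\end{equation}
Indeed, in elementary symmetric functions $\Pi_2=2e_2$ and $\Pi_3=3(e_1e_2-e_3)$. In those of $k_0=-\sum k_i,k_1,\dots,k_n$ we have $\Pi_3=-3e_3$ and $\Pi_5=5(e_2e_3-e_5)$. In both cases the common zero set has codimension two.

The first lemma can also be deduced from~\cite{SW}. It gives Theorem~\ref{thmC}(a), on restricting to an interval where the first nonzero $b_m$ has no zeros.

\begin{lem}\label{m12}
The type $m$ is $1$ or $2$.
\end{lem}
\begin{proof}
Normalize $Q$ at a point. By \eqref{R2}, the lowest form of $Q_2$ is $\frac{m+1}{2m+1}bk_{12}\Pi_{2m+1}/\Pi_{m+1}$. The part of degree $m+2$ of \eqref{R3}, evaluated at $(1,1,1)$, gives
\[
3^{m+1}-3=\frac{6(m+1)}{2m+1}\Bigl(\frac{3^{2m+1}-2^{2m+1}-1}{3^{m+1}-2^{m+1}-1}-2^m-1\Bigr).
\]
The bracket equals $(3^m-1)\bigl(1-\frac{2^m-1}{3^{m+1}-2^{m+1}-1}\bigr)$. So the equation reduces to $3^{m+1}=(m+2)2^{m+1}-2m-1$. This is impossible for $m\ge3$, since then $(3/2)^{m+1}>m+2$.
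\end{proof}

\begin{lem}\label{visc}
If $m=1$, then
\begin{equation}\label{kappa}
\p_k\kappa=\kappa\,\p_u\kappa+\frac{a-b_1'}{b_1}\,\kappa^2,\qquad \kappa|_{k=0}=2b_1 .
\end{equation}
Hence $b_1$ and $a$ determine all the $b_j$.
\end{lem}
\begin{proof}
Normalize $Q$ at $c$ and work at $u=c$. Since $\Delta_P(k_1,k_2)$ is $k_1k_2$ times a unit, $k_1k_2k_3N_P$ and $k_1k_2k_3N_Q$ are power series. By \eqref{R3b} and~\eqref{coprime}, $\Delta_P$ divides $k_1k_2k_3N_P$.

Put $p=\p_uP_1$, $W=\p_kP_1-u$ and $\mu=(a-b')/b$, and write $P_2(k,s)=p+p^*s+O(s^2)$. We have
\[
\Delta_P(k,s)=Ws+\tfrac12(W_k-2b)s^2+O(s^3),\qquad
B(k,s)=\frac p{Ws}+\frac{p^*}W-\frac{p\,(W_k-2b)}{2W^2}+O(s).
\]
The equation $\Delta_P(k,s,t)=0$ has a solution $t=-s+2bs^2/W+O(s^3)$ in $\CC((k))[[s]]$, and $N_P(k,s,t)$ vanishes on it. On this solution $1/s+1/t=-2b/W+O(s)$, whence
\[
B(k,s)P_2(k+s,t)+B(k,t)P_2(k+t,s)=\p_k(p^2/W)+O(s).
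\]
From $P_2(s,t)=s+t+b'(s^2+t^2)+2ast+\cdots$ we also get $B(s,t)=\mu-1/W+O(s)$. So the constant term of $N_P=0$ is
\[
p_u=\p_k(p^2/W)+(\mu-1/W)\,p .
\]
Substituting $W=\kappa p$ and $p_k-1=W_u$ gives~\eqref{kappa}. This equation determines $\kappa$, and then \eqref{omega} determines~$\omega_1$.
\end{proof}

\begin{lem}\label{odd}
If $m=2$, then $P_1$ is odd in $k$ and $P_2(k,-k)=0$. In particular $a\equiv0$.
\end{lem}
\begin{proof}
Normalize $Q$ at $c$. We first show that $\Delta_P$ divides $\Delta_Q$ in two variables at $u=c$. We have $\Delta_P=k_1k_2\pi$, where $\pi=3bk_{12}+\cdots$ is prime, and $k_1k_2$ divides $\Delta_Q$. Suppose that $\pi\nmid\Delta_Q$. Then $\pi\mid P_2$ by~\eqref{R2}, so $k_1k_2B=\frac1{3b}+\cdots$ is a power series. Hence so are $k_1k_2k_3N_Q$ and
\[
k_1k_2k_3N_P=-\frac{k_{123}^2}{3b}+\cdots .
\]
The latter is coprime to $\Delta_P=3bk_{12}k_{13}k_{23}+\cdots$. By \eqref{R3b}, $\Delta_P$ divides $\Delta_Q$ in three variables. Setting $k_3=0$ gives a contradiction. Therefore
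\begin{equation}\label{H2}
\Delta_Q(k_1,k_2)=\bigl(b(k_1^2+k_1k_2+k_2^2)+\cdots\bigr)\Delta_P(k_1,k_2).
\end{equation}

Suppose that $\gamma(u)k^{2l}$, $l\ge2$, is the first even term of $P_1$ with $\gamma\not\equiv0$, and take $c$ with $\gamma(c)\ne0$. The first even term of $\kappa$ is $2l\gamma k^{2l-2}$. By~\eqref{omega}, the even part of $\omega_j$ is $O(k^{2l+2j-2})$, and that of $\omega_2$ begins with $\frac{2l+3}{2l+2}b\gamma k^{2l+2}$. So this is the first even term of $Q_1$ at~$c$. But \eqref{H2} at $(k,-k)$ says that this term is $b\gamma k^{2l+2}$. This contradiction shows that $P_1$ is odd. By \eqref{omega}, so is~$Q_1$.

Now $\Delta_P$ and $\Delta_Q$ in three variables are divisible by $k_{12}k_{13}k_{23}$, and the first quotient is a unit. Hence $H=\Delta_Q/\Delta_P$ lies in $\OO[[k_1,k_2,k_3]]$. By \eqref{omega} and \eqref{lead},
\begin{equation}\label{H}
H=h'(u)+O(k^2),\qquad H|_{u=c}=b\sum_{i\le j}k_ik_j+\cdots .
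\end{equation}
Write $H(k_1,k_2)$ for $H(k_1,k_2,0)$, so that $Q_2=HP_2$. Oddness gives $H(k,l)=H(k+l,-k)$. So \eqref{R3} at $(k,-k,l)$ reduces to
\[
P_2(0,l)\,P_2(k,-k)\,\bigl(H(k,-k)-H(0,l)\bigr)=0 .
\]
The first factor is $l+\cdots$ and the last is $b(k^2-l^2)+\cdots$. So $P_2(k,-k)=-2ak^2+\cdots$ vanishes at every~$c$.
\end{proof}

\begin{thm}\label{unique}
Let $P$ and $\tilde P$ be of type $1$ or $2$, with the same quasilinear part and the same~$a$. If they have nontrivial symmetries $Q$ and $\tilde Q$ with the same leading term, then they are Miura equivalent.
\end{thm}
\begin{proof}
Put $A=P-\tilde P$. For $X\in\mm^n$, $n\ge2$, the Miura transformation $e^{\ad X}$ keeps $P$ modulo $\mm^n$ and replaces $P_n$ by $P_n-\Delta_PX_n$. We use such transformations, applied to $P$ and $Q$, to remove~$A$.

By \cite[Theorem 3.8]{LZ}, every equation \eqref{pde} is Miura equivalent to one in which no monomial of degree at least~$3$ contains~$u_1$. Bring $P$ and $\tilde P$ to this form. Then $A\in\mm^2$ does not contain $u_1$, so $A_2$ is divisible by $k_1^2k_2^2$. For $m=2$ it is also divisible by $k_{12}$, by Lemma~\ref{odd}. Up to a unit, $\Delta_P$ is $k_1k_2$ for $m=1$ and $k_1k_2k_{12}$ for $m=2$. Thus $A_2/\Delta_P$ is the symbol of some $X\in\mm^2$, and we can achieve $A\in\mm^3$.

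Now let $A\in\mm^n$ with $n\ge3$. Let $d$ be the lowest homogeneous part of $A_n$ that is not identically zero on~$J$. We claim that $\Pi_{m+1}$ divides~$d$. It suffices to check this at each $c\in J$. Normalize $Q$ and $\tilde Q$ at~$c$ and put $C=Q-\tilde Q$. Then
\begin{equation}\label{diff}
[P,C]=[\tilde Q,A].
\end{equation}
By~\eqref{omega}, $C\in\mm^2$. Taking successive symbols in \eqref{diff} gives $C\in\mm^n$ and $\Delta_PC_n=\Delta_QA_n$. By~\eqref{lead}, $\Pi_{m+1}$ divides $\Pi_{2m+1}d$. The claim follows from \eqref{coprime} unless $(m,n)=(2,3)$. That case is Lemma~\ref{resonant}.

As $n\ge3$, no $k_i$ divides $\Pi_{m+1}$. So $d/(b\Pi_{m+1})$ is the symbol of a homogeneous $X\in\mm^n$, and $e^{\ad X}$ removes~$d$. Repeating this gives $A\in\mm^{n+1}$. Only finitely many of the generators $X$ have a given degree, so the product of all these transformations converges. It takes $P$ to~$\tilde P$.
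\end{proof}

\section{Solution to Problem A}\label{secA}
The construction below is modelled on Givental's group action~\cite{Giv}, in the tree form introduced for F-cohomological field theories in~\cite{ABLR}. What we change is that the series $R(z)$ becomes an operator with variable coefficients.

Let $\F=\sum_{g\ge0}\e^{2g}\F_g$, where $\F_g=\sum_n\frac1{n!}\sum\langle\tau_{i_1}\cdots\tau_{i_n}\rangle_g\,t_{i_1}\cdots t_{i_n}$. Put $q_i=t_i-\delta_{i,1}$ and $\p_i=\p/\p q_i$. We use three standard facts \cite{Wit,Kon,DZ}.

\begin{itemize}
\item[(i)] \emph{Dilaton equation and dimension.} For $n\ge1$, the derivative $\p_{i_1}\cdots\p_{i_n}\F_g$ is a power series in $q_0$ over $\mathbb Q[q_1^{-1},q_2,\dots]$. It is homogeneous of degree $2-2g-n$ in~$\bq$, and its order in $q_0$ is at least $\sum i_l-3g+3-n$. At $\bq=(0,T_1,T_2,\dots)$ it equals $V_g(i_1,\dots,i_n)$ if $2g-2+n>0$, and $0$ otherwise.

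\item[(ii)] \emph{String equation.} We have $\sum_iq_{i+1}\p_i\F+q_0^2/2=0$. In genus zero, $\sum_iq_i(\p_0^2\F_0)^i/i!=0$.

\item[(iii)] \emph{Witten--Kontsevich theorem.} We have $\p_i\p_j\F=\Omega_{ij}$, where $\Omega_{ij}$ is a polynomial in $\e^2$, $w=\p_0^2\F$ and $w_n=\p_0^nw$. Its monomials $\e^{2g}w^lw_{\lambda_1}\cdots w_{\lambda_\ell}$, $\lambda_i\ge1$, satisfy $|\lambda|=2g$ and $g+l+\ell=i+j+1$. Moreover,
\begin{equation}\label{Om}
\frac{\p\Omega_{ij}}{\p w}=\Omega_{i-1,j}+\Omega_{i,j-1}+\delta_{i,0}\delta_{j,0},\qquad
\Omega_{0i}=\frac{\e^{2i}w_{2i}}{4^i(2i+1)!!}+\text{nonlinear terms},
\end{equation}
where terms with a negative index are zero.
\end{itemize}
In particular $\Omega_{ij}$ lies in the ideal $(w,\e)$ and tends to $0$ in the $(w,\e)$-adic topology as $i+j\to\infty$. Together with (i), this makes all the sums below converge.

\begin{proof}[Proof of Theorem~\ref{thmA}]
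\emph{Step 1. A fixed point equation.} Consider
\begin{equation}\label{fix}
q_i=T_i+\sum_{j\ge0}E_{ij}\,\p_j\F(\bq),\qquad q_i\in T_i+\e\B,\quad i\ge0 .
\end{equation}
Since $T_0=0$, the first and second derivatives of $\F$ at such a point lie in~$\e\B$. So \eqref{fix} has a unique solution, found by iteration, and $\deg q_i=-1$. Put
\[
w=\p_0^2\F(\bq),\qquad u=y_0=v+w,\qquad y_n=\p_0^{n+2}\F(\bq)\quad(n\ge1).
\]
Expanding the iteration by Taylor's formula at $(T_i)$ gives the usual sum over rooted trees. By~(i), the result for $u$ is~\eqref{main}. By (i) and~(ii), the $y_n$ satisfy the first hypotheses of Lemma~\ref{crit}.

Define $q_{-1-j}=(-1)^{j+1}\p_j\F(\bq)$ for $j\ge0$. The triangular matrices $(R_{nm})_{n,m\ge0}$ and $(S_{nm})_{n,m\ge0}$ are mutually inverse, so \eqref{fix} is equivalent to
\begin{equation}\label{Rq}
\sum_{m\le n}R_{nm}(v)\,q_m=\phi_n,\qquad n\ge0 .
\end{equation}

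\emph{Step 2. The flows.} For $m\in\mathbb Z$ put $\xi_m=D_hq_m-q_{m+1}D_hv$. The definition of $R_{nm}$ gives $R_{nm}'=R_{n+1,m}-R_{n,m-1}$. Hence for all $n\in\mathbb Z$
\begin{equation}\label{DRq}
D_h\sum_mR_{nm}q_m=\sum_mR_{nm}\xi_m+D_hv\sum_mR_{n+1,m}q_m .
\end{equation}
Differentiating the string equation gives $\sum_iq_{i+1}\p_iq_{-1-j}=q_{-j}$ and $\sum_iq_{i+1}\p_i\p_0^{n+2}\F=-\delta_{n,0}$. Together with \eqref{Dphi} and~\eqref{Rq}, these identities yield
\begin{gather}
\sum_{m\le n}R_{nm}\xi_m=h^{(n)}(v)\quad(n\ge0),\qquad
\xi_{-1-j}=(-1)^{j+1}\sum_{i\ge0}\Omega_{ij}\xi_i\quad(j\ge0),\label{lin}\\
D_hy_n=\sum_{i\ge0}\xi_i\,\Omega_{0i}^{(n+1)}\quad(n\ge0).\label{Dy}
\end{gather}
Here $\Omega_{0i}^{(n+1)}$ is the polynomial representing $\p_0^{n+1}\Omega_{0i}$, and all the $\Omega$'s are evaluated at $(w,y_1,y_2,\dots)$.

\emph{Step 3. Polynomiality.} Regard $v,w,y_1,y_2,\dots$ as independent variables. Since $\Omega_{ij}\in(w,\e)$, the linear system \eqref{lin} has a unique solution in $\OO[y_1,y_2,\dots][[w,\e]]$, where $\OO$ consists of functions of~$v$. It has a unique solution in $\B$ for the same reason, so the first solution specializes to the second.

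Let $\nabla=\p/\p v-\p/\p w$ and $\eta_m=\nabla\xi_m-\xi_{m+1}$. Apply $\nabla$ to~\eqref{lin}, using the formula for $R'_{nm}$ and~\eqref{Om}. We obtain
\[
\sum_{m\le n}R_{nm}\eta_m=0\quad(n\ge0),\qquad \eta_{-1-j}=(-1)^{j+1}\sum_{i\ge0}\Omega_{ij}\eta_i\quad(j\ge0).
\]
By uniqueness $\eta=0$, that is, $\nabla\xi_m=\xi_{m+1}$. Also $\nabla\Omega^{(n+1)}_{0i}=-\Omega^{(n+1)}_{0,i-1}$. So $\nabla$ annihilates the right-hand side of~\eqref{Dy}, which is therefore unchanged when $(v,w)$ is replaced by $(v+w,0)=(u,0)$. Hence $D_hy_n\in\Y$, and Lemma~\ref{crit} shows that $\mathrm{KdV}_R$ is an integrable equation~\eqref{pde}.

\emph{Step 4. Conservation laws.} Put $\Theta=-\sum_mR_{-1,m}q_m=O(\e^2)$, and let $f'=h$. By \eqref{DRq} and $\phi_0=0$,
\[
f(v)+D_h\Theta=f(v)-\sum_mR_{-1,m}\xi_m .
\]
Applying $\nabla$ to the right-hand side gives $h-\sum_mR_{0m}\xi_m=0$, so this element lies in~$\Y$. Thus $\tilde u=v+\p_x\Theta$ is a Miura transform of~$u$, and $D_h\tilde u=\p_x(f(v)+D_h\Theta)$ is a conservation law. All these expressions are even in~$\e$.

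\emph{Step 5. The quasilinear part.} Let $\mm$ be the closed ideal of $\Y$ generated by the $y_n$, $n\ge1$; it is also generated by the $u_n$, $n\geq 1$. Each $D_h$ acts $\OO$-linearly on $\mm/\mm^2$. Evaluate \eqref{lin} and \eqref{Dy} at $(v,w)=(u,0)$. Modulo $\mm$ we get $\xi_i=\sum_{n=0}^iS_{in}(u)h^{(n)}(u)$. Put $\e=1$ and identify $y_n$ with~$z^n$. By~\eqref{Om}, $D_h$ acts on $\mm/\mm^2$ as multiplication by $\sum_nh^{(n)}\Lambda_n(z)$, and this series is also the class of~$D_hu$. So $u_n$ corresponds to $\Lambda_0^n$, and $u_t$ to $u\Lambda_0+\Lambda_1$. This proves~\eqref{disp}.

Write $R^{-1}=\sum_j\sigma_j\p_v^{-j}$. Then $S_{in}$ is $\sigma_{i-n}$ plus a combination of derivatives of earlier~$\sigma_j$. The coefficient of $z^3$ in \eqref{disp} says that $12b_2\sigma_0^2=1$; in particular $\mathrm{KdV}_R$ is dispersive. For $j\ge1$, the coefficient of $z^{2j+3}$ says that
\[
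\frac{1}{4^{j+1}(2j+1)!!}\Bigl(\frac1{2j+3}-1\Bigr)\sigma_j-b_{2j+2}\,\sigma_0^{2j+3}
\]
is a differential polynomial in $\sigma_0,\dots,\sigma_{j-1}$ and $b_2,\dots,b_{2j}$. So any $b_2,b_4,\dots$ with $b_2$ invertible determine the $\sigma_j$, uniquely once the sign of $\sigma_0$ is chosen. Changing this sign replaces $R$ by $-R$. This finishes (a) and~(b).

\emph{Step 6.} Let $P$ be dispersive with a nontrivial symmetry. By Lemma~\ref{odd}, $a$ and the odd $b_m$ vanish. By~(b), some $\mathrm{KdV}_R$ has the same quasilinear part. Theorem~\ref{unique} gives~(c).
\end{proof}

\begin{emp}
For $R=\exp(\rho_1\p_v^{-1}+\rho_2\p_v^{-2}+\cdots)$ with constant $\rho_j$, formula~\eqref{disp} gives
\[
b_2=\frac1{12},\qquad b_4=\frac{\rho_1}{60},\qquad b_6=\frac{\rho_1^2}{210}+\frac{\rho_2}{1120}.
\]
These agree with the values computed in \cite{BXY} for double ramification hierarchies.
\end{emp}

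\begin{emp}
Let $R=\p_v^{1/2}\circ\rho(v)\circ\p_v^{-1/2}$. Then $S_{in}=\binom{i+1/2}{i-n}(1/\rho)^{(i-n)}$, so that
$\Lambda_0=z/\rho(u+z^2/8)$ and $\Lambda_1=z^2\Lambda_0/12$. For $\rho=\sqrt{8v}$ we get $b_{2g}=2u/3$ for all~$g$. This is the quasilinear part of the Camassa--Holm equation
\[
u_t-\e^2u_{xxt}=uu_x-\e^2\bigl(\tfrac23u_xu_{xx}+\tfrac13uu_{xxx}\bigr),
\]
which is integrable \cite[Proposition 5.1]{LZ}. So on $u>0$ its quasi-triviality is \eqref{main} with this~$R$, followed by a Miura transformation.
\end{emp}

\section{Solution to Problem B}\label{secB}
For constant $\alpha$ and $\beta$, the integral \eqref{gauss} is the Cole--Hopf integral used for the Burgers hierarchy in \cite{Zhou,DY}. In general, put $T_n=\p_s^{n+1}\bigl(\alpha(s)\int_v^s\beta\phi\bigr)|_{s=v}$. This is $\alpha\beta\phi_n$ plus an $\OO$-linear combination of earlier~$\phi_m$. The meaning of \eqref{gauss} is
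\begin{equation}\label{wick}
\langle f\rangle=\mathbb E\Bigl[f(v+z)\exp\Bigl(\frac1\e\sum_{n\ge2}\frac{T_nz^{n+1}}{(n+1)!}-\alpha(v+z)\theta+\frac12\log\frac{v_1}{\alpha(v)\beta(v)}\Bigr)\Bigr],
\end{equation}
where $z$ is a formal centred Gaussian variable of variance $-\e/T_1=\e v_1/(\alpha\beta)$. Since $\alpha$ has no zeros, the equation $\langle1\rangle=1$ determines $\theta\in\B$ order by order, and $\deg\theta=0$.

\begin{proof}[Proof of Theorem~\ref{thmB}]
Define the rescaled cumulants $y_n$ by
\[
\log\langle e^{\lambda s}\rangle=\sum_{n\ge0}\e^ny_n\frac{\lambda^{n+1}}{(n+1)!},\qquad y_0=u .
\]
The expansion in connected Feynman graphs shows that $y_n\in\B$ and $\deg y_n=n$. Modulo $\e$ only trees contribute, and they give the critical point: $z=\sum_{n\ge1}y_nx^n/n!$ solves $x+\sum_{n\ge1}T_nz^n/n!=0$. So the first part of Lemma~\ref{crit} applies. For every $f\in\OO$,
\[
\langle f\rangle=\exp\Bigl(\sum_{n\ge1}\frac{\e^ny_n}{(n+1)!}\,\p_u^{n+1}\Bigr)f(u)\in\Y .
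\]

By \eqref{Dphi}, $D_h\phi(s)=h(s)$ at fixed~$s$. Choose $\eta$ with $\eta'=\beta h$, and put $C_h=\eta(v)+\e D_h\theta$. Differentiating \eqref{gauss} and using $\phi(v)=0$, we find
\[
\e D_h\langle f\rangle=\langle f\alpha\eta\rangle-C_h\langle f\alpha\rangle .
\]
The case $f=1$ gives $C_h=\langle\alpha\eta\rangle/\langle\alpha\rangle\in\Y$. Hence $\e D_h\langle f\rangle\in\Y$ for all~$f$. Cumulants are polynomials in moments, so $\e^{n+1}D_hy_n\in\Y$. Since $\Y\cap\e\B=\e\Y$, we get $D_hy_n\in\Y$, and Lemma~\ref{crit} gives integrability.

From \eqref{wick} we compute, with some $\chi\in\OO$,
\[
u=v+\e X+O(\e^2),\qquad X=\frac1{2\alpha\beta}\Bigl(\frac{v_2}{v_1}-\frac{\alpha'}\alpha\,v_1\log v_1\Bigr)+\chi v_1 .
\]
Now $P^{[1]}=(D_v-v\p_x-v_1)X$. This operator is $\OO$-linear and sends $v_2/v_1$, $v_1\log v_1$, $v_1$ to $v_2$, $v_1^2$, $0$. This proves~\eqref{ab}.

Equations \eqref{ab} can be solved for $\alpha,\beta$ whenever $b_1$ has no zeros. The last assertion of the theorem now follows from Lemma~\ref{visc} and Theorem~\ref{unique}.
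\end{proof}

A viscous conservation law has $a=b_1'$, which corresponds to $\beta=1$. In this case $C_1=v+\e\p_x\theta$ is a Miura transform of~$u$ and $D_hC_1=\p_xC_h$. So integrable conservation laws exist for every invertible~$b_1$.

\section{Solution to Problem C}\label{secC}
We conjugate the Riemann hierarchy by canonical transformations that have poles at $u_1=0$. The poles of the new Hamiltonians are detected by a residue at a nondegenerate critical point of $u(x)$. There the flows act as translations, so the residues can be cancelled. A grading shows that no pole at $u_2=0$ arises in the process.

Let $\RR=\OO[u_1^{\pm1},u_2,\dots]$, and write $\int A$ for the class of $A$ in $\RR/\p_x\RR$. These classes form a Lie algebra under
\[
\Bigl\{\int A,\int A'\Bigr\}=\int\frac{\delta A}{\delta u}\,\p_x\frac{\delta A'}{\delta u},\qquad\text{and}\qquad
\Bigl\{\int A,\int f(u)\Bigr\}=\int D_{f''}A .
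\]
A class is \emph{polynomial} if it has a density in $\OO[u_1,u_2,\dots]$. Give $u_j$, $j\ge1$, the \emph{weight} $3-j$. Only $u_1$ and $u_2$ have positive weight.

Put $\KK=\CC[u_2^{\pm1},u_3,\dots]$ and $U(x)=u+\sum_{j\ge2}u_jx^j/j!$. Substituting $U^{(j)}(x)$ for $u_j$, $j\ge0$, turns $A\in\RR$ into a Laurent series $A[U]$ over $\OO\otimes\KK$. Let $\Res A$ be the coefficient of $x^{-1}$ in $A[U]$. It depends only on $\int A$, and it vanishes for polynomial classes.

\begin{lem}\label{res}
\emph{(a)} If every monomial of $A$ has nonnegative weight and $\Res A=0$, then $\int A$ is polynomial.

\emph{(b)} If $\p_x\,\delta A/\delta u$ is a polynomial, then $\Res A$ does not depend on~$u_2$.
\end{lem}
\begin{proof}
(a) A monomial of nonnegative weight with a negative power of $u_1$ must contain~$u_2$. So each singular term of $A$ is $u_1^{-p}u_2G$, with $p\ge1$ and $G\in\OO[u_2,u_3,\dots]$. If $p\ge2$, replace it by $u_1^{1-p}\p_xG/(p-1)$. This preserves the class, lowers the order of the pole, and does not lower weights. We end with a polynomial plus a single term $u_2G/u_1$. Its residue is $G$, so $G=0$.

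(b) The series $(\delta A/\delta u)[U]$ has no pole, because its derivative has none. Integration by parts shows that $\p(\Res A)/\p u_2$ is the residue of $\frac12x^2(\delta A/\delta u)[U]$, which is zero.
\end{proof}

For $j\ge1$ define a derivation $\delta_j$ of $\KK$, extended $\OO$-linearly, by $\delta_jU=(U-u)^jU'/j!$. This is consistent because the right-hand side is $O(x^3)$; in particular $\delta_ju_2=0$. We have $h(U)U'=h(u)U'+\sum_{j\ge1}h^{(j)}(u)\delta_jU$, and an $x$-derivative has no residue. Therefore
\begin{equation}\label{resD}
\Res D_hA=\sum_{j\ge1}h^{(j)}(u)\,\delta_j\Res A .
\end{equation}
Solve $U(x)-u=u_2z^2/2$ by a series $x=z+\sum_{m\ge2}x_mz^m$. Then $\KK=\CC[u_2^{\pm1},x_2,x_3,\dots]$. The element $x_m$ has degree $m-1$ and weight $1-m$, and $u_2^{m-1}x_m$ is a polynomial. Applying $\delta_j$ to the defining equation at fixed $z$ gives
\begin{equation}\label{transl}
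\delta_j=-\frac{(u_2/2)^j}{j!}\,\frac{\p}{\p x_{2j}} .
\end{equation}
The derivation $\delta_j$ raises degree by $1$ and weight by $3j-1$.

For an integer $r\ge1$ let $\OO_r$ be the space of polynomials of degree at most $r+2$. Let $\OO_\infty=\OO$.

\begin{prop}\label{extend}
Let $1\le r\le\infty$. Let $\gamma\in\CC[u_2,u_3,\dots]$ be homogeneous of degree $N-2$ and of weight $8+\sigma$, where $\sigma\ge0$. Assume that $\delta_j\gamma=0$ for all $j\le r$. Then there are $\gamma_1=\gamma,\gamma_2,\ldots\in\CC[u_2,u_3,\dots]$, with $\gamma_k$ of degree $kN-2$ and weight $8+k\sigma$, such that
\[
\HH_f=\cdots e^{\e^{2N}\ad K_2}\,e^{\e^{N}\ad K_1}\int f(u),\qquad K_k=\int\frac{u_2\gamma_k}{u_1},
\]
is polynomial to all orders in $\e$ for every $f\in\OO_r$.
\end{prop}
\begin{proof}
Suppose that $\gamma_1,\dots,\gamma_{k-1}$ have been chosen. Let $\sum_i\e^{iN}\HH_{f,i}$ be the image of $\int f$ under the first $k-1$ exponentials. Assume that $\HH_{f,i}$ is polynomial for $i<k$ and $f\in\OO_r$.

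We first keep track of the gradings. Give $f^{(j)}(u)$ the weight $-3j$. Then $\p_x$ has weight $-1$, and $\p/\p u_j$ has weight $j-3$ for all $j\ge0$. The density of $K_i$ has weight $7+i\sigma$ and degree $iN-1$. So $\ad K_i$ raises weight by $i\sigma$ and degree by~$iN$. It follows that
\begin{equation}\label{form}
\HH_{f,k}=\int\sum_{j\ge0}f^{(j)}(u)A_j,
\end{equation}
where the sum is finite, and $A_j\in\CC[u_1^{\pm1},u_2,\dots]$ is independent of $f$, of degree $kN$ and of weight $3j+k\sigma\ge0$. This remains true after the $k$th exponential is applied.

If $f$ is a polynomial of degree at most two, then $\int f$ is central and $\HH_{f,k}=0$. The residue lowers degree by one and raises weight by one. Hence
\[
\Res\HH_{f,k}=\sum_{j\ge1}f^{(j+2)}(u)\,\alpha_j,
\]
a finite sum, with $\alpha_j\in\KK$ of degree $kN-1$ and weight $3j+7+k\sigma$.

The images of $\int f$ and $\int\tilde f$ commute. For $f,\tilde f\in\OO_r$, the coefficient of $\e^{kN}$ in their bracket shows that $D_{\tilde f''}\HH_{f,k}-D_{f''}\HH_{\tilde f,k}$ is polynomial. By~\eqref{resD}, $\delta_i\alpha_j=\delta_j\alpha_i$ for $i,j\le r$. By \eqref{transl} and the Poincar\'e lemma for polynomials, there is $\gamma_k\in\KK$ with
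\[
\delta_j\gamma_k=-\alpha_j\qquad\text{for all }j\le r .
\]
Taking a homogeneous component, we may assume that $\gamma_k$ has degree $kN-2$ and weight $8+k\sigma$. For $k=1$ all $\alpha_j$ vanish, and we choose $\gamma_1=\gamma$. The weight of $\gamma_k$ is positive, while $u_3,u_4,\dots$ have nonpositive weights. So $\gamma_k$ contains no negative power of~$u_2$, and $K_k\in\RR/\p_x\RR$.

The $k$th exponential keeps the lower coefficients and adds $D_{f''}K_k$ to $\HH_{f,k}$. Since $\Res K_k=\gamma_k$, the new coefficient has zero residue for $f\in\OO_r$, by~\eqref{resD}. By \eqref{form} and Lemma~\ref{res}(a), it is polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Part (a) was deduced from Lemma~\ref{m12}. In the setting of Proposition~\ref{extend}, the flows
\begin{equation}\label{flows}
u_s=\p_x\frac{\delta\HH_f}{\delta u}=f''(u)u_1+\e^N\p_x\frac{\delta}{\delta u}D_{f''}K_1+O(\e^{2N}),\qquad f\in\OO,
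\end{equation}
commute, have degree one, and are polynomial for $f\in\OO_r$. Our equation is the flow with $f=u^3/6$.

(b) Take $r=\infty$ and $\gamma=u_2^{g-1}/(3g-2)$. Its weight is $g-1\ge8$, and $N=2g$. The derivation $D_u-u\p_x$ sends $u_1$ to $u_1^2$ and $u_2$ to $3u_1u_2$, so
\[
D_uK_1=\frac1{3g-2}\int(D_u-u\p_x-u_1)\frac{u_2^g}{u_1}=\int u_2^g .
\]
This gives an integrable equation~\eqref{exotic}. The $K_k$ do not contain $u$, so $\p\HH_f/\p u=\HH_{f'}$. In particular $\p\HH_{u^3/6}/\p u=\HH_{u^2/2}=\int u^2/2$. A Hamiltonian deformation of the Riemann hierarchy with Poisson operator $\p_x$ and with this property is tau-symmetric (\cite[Proposition~3.1]{BDGR}, \cite[Remark~3.3]{BR}). Since $b_2=0$, it is not equivalent to a Hodge hierarchy.

Suppose that a Miura transformation takes $u_t=uu_1$ to~\eqref{exotic}. The time-$\e$ map of any flow $u_s=h(u)u_1$ is a Miura transformation preserving $u_t=uu_1$. So we may assume that the first nonzero correction in our transformation is $\e^mX$ with $m\ge2$. The first correction to the equation is then $\e^m[X,uu_1]$, which is nonzero by Lemma~\ref{kernel}. Hence $m=N$, and the same lemma gives $X=\pm\p_x\,\delta K_1/\delta u$. But $\Res K_1=\gamma$ depends on~$u_2$. This contradicts Lemma~\ref{res}(b).

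(c) Take $\gamma=u_2^{2r+9}x_{2r+2}$. This is a polynomial of weight~$8$. By~\eqref{transl}, $\delta_j\gamma=0$ for $j\ne r+1$, and $\delta_{r+1}\gamma$ is a nonzero multiple of $u_2^{3r+10}$. The equation has a symmetry for each polynomial $h$ of degree at most~$r$. Since $N>2$, all its $b_m$ vanish by~(a).

Conversely, by Lemma~\ref{kernel} a symmetry with leading term $h(u)u_1$ must coincide with \eqref{flows} for $f''=h$. By Lemma~\ref{res}(b), $\Res D_hK_1=h^{(r+1)}(u)\,\delta_{r+1}\gamma$ is then independent of~$u_2$. So $h^{(r+1)}\equiv0$.
\end{proof}

\section{Conclusion}\label{secEnd}
Let \eqref{pde} be integrable. On each component of an open dense subset of~$J$, one of three cases occurs.

\smallskip
\noindent a) The equation is viscous. It is classified by $b_1$ and $a$, and its quasi-triviality is given by the Gaussian integral~\eqref{gauss}.

\smallskip
\noindent b) The equation is dispersive. It is classified by $b_2,b_4,\dots$, or equivalently by $\pm R$, and its quasi-triviality is given by the intersection numbers of $\psi$-classes through~\eqref{main}.

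\smallskip
\noindent c) The quasilinear part vanishes. This class contains the first order equations of \cite[Example~4.9]{LZ} and the equations of Theorem~\ref{thmC}(b).

\smallskip
In cases a) and b) the remaining polynomial Miura factor is produced by the elimination in Theorem~\ref{unique}; we do not give a closed formula for it. We have not classified the equations in case~c). In particular, we do not claim that the bound $g\ge9$ in Theorem~\ref{thmC} is optimal.

\appendix
\section{The resonant cubic term}\label{app}
\begin{lem}\label{resonant}
In the proof of Theorem~\ref{unique}, let $m=2$ and $n=3$. Then at $u=c$ the form $d$ is divisible by $\Pi_3=3k_{12}k_{13}k_{23}$.
\end{lem}
\begin{proof}
Let $N=\deg d$ and $\chi(k,l)=d(k,-k,l)|_{u=c}$. By symmetry it suffices to show that $\chi=0$.

With $H$ as in~\eqref{H}, we have $C_3=HA_3$ and $\tilde Q_2=Q_2=HP_2$ on~$J$. Let $\mathbf k^{i}$ be the triple obtained from $(k_1,\dots,k_4)$ by deleting~$k_i$. Let $\mathbf k^{ij}$ be the triple obtained by replacing $k_i,k_j$ with their sum. By \eqref{br}, the fourth symbol of \eqref{diff} is
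\begin{align*}
0=\Delta_PC_4-\Delta_QA_4
&+\sum_iP_2(k_i,k_{1234}-k_i)\,A_3(\mathbf k^{i})\bigl(H(\mathbf k^{i})-H(k_i,k_{1234}-k_i)\bigr)\\
&-\sum_{i<j}P_2(k_i,k_j)\,A_3(\mathbf k^{ij})\bigl(H(\mathbf k^{ij})-H(k_i,k_j)\bigr).
\end{align*}
Put $u=c$ and $(k_1,\dots,k_4)=(k,-k,l,t)$. Take the coefficient of~$t$, keep its part of degree $N+2$, and divide by~$b$.

By oddness, $\Delta_P=t(3bl^2+\cdots)+O(t^2)$ and $\Delta_Q=t\,O(l^4)+O(t^2)$. At $t=0$ we have $A_4=\p_uA_3$, which has order at least~$N$, and $C_4=\p_u(HA_3)=\chi+\cdots$ by~\eqref{H}. So the first two terms contribute $3l^2\chi$.

In the two sums we may replace $P_2$, $A_3$ and $H$ by their lowest forms. The term $\{i,j\}=\{1,2\}$ vanishes because $P_2(k,-k)=0$. In the terms $i=1,2$ and $\{i,j\}=\{1,3\},\{2,3\}$, both $A_3$ and the difference of the $H$'s vanish at $t=0$, so they do not contribute. The other terms, with their signs, are as follows.
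\[
\begin{array}{c|c|c}
\text{index}&\text{lowest form divided by }b&\text{coefficient of }t\\[2pt]\hline
\rule{0pt}{13pt}4&(l+t)(k^2-lt-t^2)\,\chi(k,l)&(k^2-l^2)\chi\\[3pt]
3&(l+t)(k^2-l^2-lt)\,\chi(k,t)&l(k^2-l^2)\chi_l(k,0)\\[3pt]
\{3,4\}&-(l+t)(k^2+lt)\,\chi(k,l+t)&-(k^2+l^2)\chi-k^2l\chi_l\\[3pt]
\{1,4\},\{2,4\}&-l(l+t)\sum_\pm(t\pm k)\,d(t\pm k,\mp k,l)&-l^2(2\chi+k\chi_k)
\end{array}
\]
Adding all contributions, we obtain
\[
l^2\bigl(\chi+k\chi_k+l\chi_l(k,0)\bigr)=k^2l\bigl(\chi_l(k,0)-\chi_l\bigr).
\]
Suppose that $\chi\neq0$, and let $k^il^j$ be its monomial with the least~$i$. On the left it contributes $k^il^{j+2}$ with the nonzero factor $1+i+\delta_{j,1}$. The right-hand side is divisible by $k^{i+2}$. This contradiction proves that $\chi=0$.
\end{proof}

\end{document}
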